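\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Nm}{\mathrm N}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}

\begin{document}

\title{On the quadratic large sieve over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large sieve for quadratic Hecke characters of an arbitrary
number field. We prove that on dyadic ranges it holds with the optimal
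constant $Q+M$, up to a factor depending only on the field. This removes
the factor $(QM)^\varepsilon$ from the inequality of Goldmakher and Louvel.
The proof uses the level one vertex operators of
$U_q(\widehat{\mathfrak{sl}}_2)$ to complete the quadratic residue symbol
to a kernel which satisfies approximate anticommutation relations.
No hypothesis on the zeros of the Dedekind zeta function is needed.
\end{abstract}

\maketitle

\section{Introduction}

Mean value estimates for real characters are a basic tool in the study of
quadratic twists of $L$-functions, of class groups and of Selmer groups.

Heath-Brown~\cite{HB} proved in 1995 that
\begin{equation}\label{e:HB}
\sum_{m\le M}\Bigl|\sum_{n\le N}b_n\Bigl(\frac nm\Bigr)\Bigr|^2
\ll_\varepsilon (MN)^\varepsilon(M+N)\sum_{n\le N}|b_n|^2,
\end{equation}
where $m$ and $n$ are odd and square-free. His inequality was extended to
$\mathbb Q(i)$ by Onodera~\cite{On} and to all number fields by Goldmakher
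and Louvel~\cite{GL}, with the same factor $(MN)^\varepsilon$.

This factor matters when a main term exceeds the error term only by a
logarithm. Over $\mathbb Q$, Li~\cite{Li} removed it for the Hecke
eigenvalues of a modular form, and thereby evaluated the second moment of
its quadratic twists. Liu~\cite{Liu} made the dependence on $\varepsilon$ in
\eqref{e:HB} explicit for arbitrary coefficients. Very recently, it was shown
in \cite{Dy} that on dyadic ranges the factor in \eqref{e:HB} may be replaced
by an absolute constant. For fields other than $\mathbb Q$, the best bound
known to us has been that of \cite{GL}.

In this paper we remove the factor, on dyadic ranges, for every number field.

\subsection{Notation}
Throughout, $F$ denotes a number field and $\Nm$ the absolute norm. Ideals
are non-zero and integral, and $\sum^*$ is a sum over square-free ideals.
Let $\mathcal X$ be the set of characters $\chi$ of
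$\mathbb A_F^\times/F^\times$ with $\chi^2=1$, and let $C(\chi)$ be the norm
of the conductor of $\chi$. We regard $\chi$ as a primitive character on
ideals, so that $\chi(\fm)=0$ exactly when $\fm$ is not prime to the
conductor. The norm of a matrix is its operator norm. All implied constants
may depend on $F$.

\subsection{Quadratic large sieve}
Our main result is the following.

\begin{theorem}\label{t:main}
For any $Q,M\ge1$ and any complex numbers $b_\fm$, we have
\[
\sum_{\substack{\chi\in\mathcal X\\ Q\le C(\chi)<2Q}}
\Bigl|\sideset{}{^*}\sum_{M\le \Nm\fm<2M}b_\fm\,\chi(\fm)\Bigr|^2
\ll (Q+M)\sideset{}{^*}\sum_{M\le \Nm\fm<2M}|b_\fm|^2 .
\]
\end{theorem}

\begin{Remark}
Neither $Q$ nor $M$ can be dropped, as one sees by taking a single non-zero
coefficient, or $b_\fm=\chi(\fm)$ for a fixed $\chi$. The theorem applies in
particular to the quadratic Hecke families of \cite{GL}. The case
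$F=\mathbb Q$ is due to \cite{Dy}, where the constant is explicit. Our proof
does not use that paper.
\end{Remark}

Summation over dyadic ranges gives the following. For $F=\mathbb Q$, a bound
with a single logarithm is obtained in the same way in \cite{Dy}.

\begin{corollary}\label{c:main}
Let $Q,M\ge1$.
\begin{enumerate}
\item For any complex numbers $b_\fm$, we have
\[
\sum_{\substack{\chi\in\mathcal X\\ C(\chi)\le Q}}
\Bigl|\sideset{}{^*}\sum_{\Nm\fm\le M}b_\fm\,\chi(\fm)\Bigr|^2
\ll (Q+M)\log\bigl(2\min(Q,M)\bigr)
\sideset{}{^*}\sum_{\Nm\fm\le M}|b_\fm|^2 .
\]
\item If $|a_\chi|\le1$ and $|b_\fm|\le1$, then
\[
\sum_{\substack{\chi\in\mathcal X\\ C(\chi)\le Q}}\
\sideset{}{^*}\sum_{\Nm\fm\le M}a_\chi b_\fm\,\chi(\fm)
\ll QM^{1/2}+Q^{1/2}M .
\]
\end{enumerate}
\end{corollary}

\subsection{Method}
The proofs in \cite{HB} and \cite{GL} are recursive. Each step loses a
constant, and also a divisor function which comes from common factors of two
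conductors. We replace the recursion by an algebraic argument, whose model is
the following classical fact. If an operator $X$ on a Hilbert space satisfies
\begin{equation}\label{e:model}
X^2=0,\qquad X^*X+\beta XX^*=1,
\end{equation}
then $XX^*X=X$, and hence $\|X\|\le1$, whatever the sign of $\beta$.
In outline, the steps are these.
\begin{enumerate}
\item We embed the matrix of quadratic residue symbols in a block matrix
$A(\fm,\fn)$, indexed by ideals which need not be square-free. It still
satisfies quadratic reciprocity. Its local components are matrix
coefficients of vertex operators.
\item Every Dirichlet series $\sum_\fm A(\fn',\fm)A(\fm,\fn)\Nm\fm^{-s}$ has
an exact functional equation, with conductor proportional to
$\Nm(\fn\fn')$, even when $\fn$ and $\fn'$ have common factors. Its
normalizing factor contains $\zeta_F(2s)$. The pole at $s=1/2$ turns the
functional equation into an anticommutation relation.
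\item We cut $A$ into pieces according to the size of $\Nm\fm/\Nm\fn$, using
slowly varying weights. The pieces satisfy relations of the type
\eqref{e:model}, up to errors which are either bounded or small compared with
the norm under consideration. The theorem of \cite{GL} is used only to know
that a regularized norm is finite.
\end{enumerate}

Correction polynomials at non-square-free indices are familiar from the
theory of multiple Dirichlet series, see Chinta and Gunnells~\cite{CG}. The
connection of their local theory with quantum affine $R$-matrices and
$q$-Fock spaces was found by Brubaker, Buciumas and Bump~\cite{BBB}, and by
these authors with Gustafsson~\cite{BBBG}. What we need in addition is a
positive definite inner product for which the local kernel is self-adjoint.

\begin{Remark}
The coefficient which plays the role of $\beta$ involves $\zeta_F(s)$ for
real $s$ between $0$ and $1$. Its sign is not known in general, and it can
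vanish, since there are fields with $\zeta_F(1/2)=0$ by Armitage~\cite{Ar}.
Thus we cannot simply discard the term $\beta XX^*$ by positivity. This is
why we need the relation $X^2=0$, and hence a kernel which is completed in
both variables.
\end{Remark}

\subsection{Organization of the paper}
Section~2 collects the results that we quote. The local kernel is constructed
in Section~3. In Section~4 we define the global kernel and prove its
functional equation. A preliminary bound is given in Section~5.
Theorem~\ref{t:main} and Corollary~\ref{c:main} are proved in Section~6.

\section{Preliminaries}

\subsection{Quadratic symbols}
We normalize the symbols in the manner of Fisher and Friedberg~\cite{FF}.
Fix a finite set $S$ of places which contains the archimedean and the dyadic
places, and whose finite members generate the narrow class group. Let $\cI$ be
the set of ideals prime to $S$. In the $\mathbb F_2$-vector space
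$\prod_{v\in S,\,v<\infty}F_v^\times/F_v^{\times2}$, choose a complement $G$
to the image of the totally positive $S$-units. In the ring of $S$-integers,
each prime $\fp\in\cI$ has a totally positive generator $\varpi_\fp$ whose
image lies in $G$. Define $\varpi_\fn$ for $\fn\in\cI$ by multiplicativity,
and let $\cl(\fn)\in G$ be its image.

By the choice of $S$, the group $G$ is a quotient of the idele class group.
Hence for a character $\eta$ of $G$, the function
$\eta(\fn):=\eta(\cl(\fn))$ comes from an element of $\mathcal X$ which is
unramified outside $S$. Let $B:G\times G\to\{\pm1\}$ be the product of the
Hilbert symbols at the finite places in $S$. We write
$B(\fm,\fn)=B(\cl(\fm),\cl(\fn))$ and $\eta_c=B(c,\cdot)$.

Let $\chi_\fn\in\mathcal X$ correspond to $F(\sqrt{\varpi_\fn})$. Outside $S$
it is ramified exactly at the primes $\fp$ with $v_\fp(\fn)$ odd. Hilbert
reciprocity gives $\chi_\fl(\fp)\chi_\fp(\fl)=B(\fp,\fl)$ for distinct primes
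$\fp,\fl\in\cI$. Define a bimultiplicative symbol by
\[
(\fm\,|\,\fn):=\prod_{\fp\ne\fl}\chi_\fl(\fp)^{v_\fp(\fm)v_\fl(\fn)}\in\{\pm1\}.
\]
It equals $\chi_\fn(\fm)$ when $\fm$ and $\fn$ are coprime, and in general
\begin{equation}\label{e:rec}
(\fm\,|\,\fn)(\fn\,|\,\fm)
=B(\fm,\fn)\prod_\fp B(\fp,\fp)^{v_\fp(\fm)v_\fp(\fn)} .
\end{equation}

The characters $\chi_\fn$ are trivial at the archimedean places. If $\fn$ and
$\fn'$ are square-free, coprime and in the same class, then
$\chi_\fn\chi_{\fn'}$ has conductor $\fn\fn'$. Thus they form a quadratic
Hecke family in the sense of \cite{GL}, and the main theorem there reads as
follows.

\begin{theorem}[Goldmakher--Louvel]\label{t:GL}
The matrix $(\chi_\fn(\fm))$, indexed by square-free $\fm,\fn\in\cI$ with
$\Nm\fm\le M$ and $\Nm\fn\le N$, has norm
$\ll_\varepsilon(MN)^\varepsilon(M+N)^{1/2}$.
\end{theorem}

\subsection{The quantum affine algebra}
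Let $0<q<1$. The algebra $U=U_q(\widehat{\mathfrak{sl}}_2)$ is generated by
$e_i,f_i,k_i^{\pm1}$ for $i=0,1$. The $k_i$ commute, and we have the $q$-Serre
relations and
\[
k_ie_jk_i^{-1}=q^{\pm1}e_j,\qquad k_if_jk_i^{-1}=q^{\mp1}f_j,\qquad
[e_i,f_j]=\delta_{ij}\frac{k_i^2-k_i^{-2}}{q-q^{-1}},
\]
with the upper signs if $i=j$ and the lower signs otherwise. We use the
coproduct
\[
\Delta(k_i)=k_i\otimes k_i,\qquad
\Delta(x)=x\otimes k_i^{-1}+k_i\otimes x\quad(x=e_i,f_i).
\]
The generators used by Jimbo and Miwa~\cite{JM} are $e_ik_i$, $k_i^{-1}f_i$
and $k_i^2$.

Let $\cL_i$ be the irreducible module generated by a vector $|i\rangle$ with
$e_j|i\rangle=0$ and $k_j|i\rangle=q^{\delta_{ij}/2}|i\rangle$. Put
$\cL=\cL_0\oplus\cL_1$. It is graded by the number of $f_j$ applied to
$|i\rangle$, and $D$ denotes the degree operator. The module $\cL$ has a
\emph{positive definite} inner product for which $|0\rangle,|1\rangle$ are
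orthonormal, $e_i^*=f_i$ and $k_i^*=k_i$. Indeed, $\cL_i$ is the submodule
generated by the empty partition in the Fock representation of Hayashi and
Misra--Miwa \cite{Ha,MM}. With our generators, $f_j$ adds and $e_j$ removes a
node of residue $j$ with the same real coefficient, so we may take the
partitions as an orthonormal basis.

Let $\tau$ be the unitary involution of $\cL$ which interchanges $|0\rangle$
with $|1\rangle$, and the generators of index $0$ with those of index $1$.

The evaluation module $V_z$ has a basis $v_+,v_-$, with
$k_1v_\pm=k_0^{-1}v_\pm=q^{\pm1/2}v_\pm$ and
\[
e_1v_-=zv_+,\quad e_0v_+=zv_-,\quad f_1v_+=z^{-1}v_-,\quad f_0v_-=z^{-1}v_+,
\]
the other actions being zero. We write $v_{+-}=v_+\otimes v_-$ and so on.
The six-vertex $R$-matrix is the homomorphism
$\check R:V_{z_1}\otimes V_{z_2}\to V_{z_2}\otimes V_{z_1}$ given by
\begin{equation}\label{e:R}
\check Rv_{\pm\pm}=v_{\pm\pm},\qquad
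\check R(v_{+-}\pm v_{-+})=\frac{z_1\pm qz_2}{z_2\pm qz_1}\,(v_{+-}\pm v_{-+}).
\end{equation}
That it commutes with $U$ is checked directly on the generators.

\subsection{Vertex operators}
Let $\widehat\cL$ be the product of the graded pieces of $\cL$, and let $V$
be a $U$-module. An \emph{intertwiner} $T:\cL\to\widehat\cL\otimes V$ is a
system of coefficients $\langle u|T|v\rangle\in V$, for $u,v\in\cL$, such that
$\langle u|T|k_iv\rangle=k_i\langle k_iu|T|v\rangle$ and
\begin{equation}\label{e:int}
\langle u|T|xv\rangle=k_i^{-1}\langle x^*u|T|v\rangle+x\langle k_iu|T|v\rangle
\qquad(x=e_i,f_i).
\end{equation}

\begin{lemma}\label{l:unique}
For $u\in\cL_{i'}$ and $v\in\cL_i$ there is $y\in U$, independent of $T$ and
$V$, such that $\langle u|T|v\rangle=y\langle i'|T|i\rangle$.
\end{lemma}

\begin{proof}
By \eqref{e:int} with $x=e_j$, we may lower the degree of $u$ until
$u=|i'\rangle$. Then \eqref{e:int} with $x=f_j$ lowers the degree of $v$,
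since $e_j|i'\rangle=0$.
\end{proof}

We quote the existence of the level one vertex operators of type~I from
Frenkel and Reshetikhin~\cite{FR} and Date, Jimbo and Okado~\cite{DJO}.
An explicit construction is given in \cite[Chapter~6]{JM}.

\begin{theorem}\label{t:VO}
There is an intertwiner
$\Phi=\Phi_+\otimes v_++\Phi_-\otimes v_-:\cL\to\widehat\cL\otimes V_1$
with $\langle1|\Phi_-|0\rangle=\langle0|\Phi_+|1\rangle=1$.
\end{theorem}

The other coefficients $\langle i'|\Phi_\pm|i\rangle$ vanish for reasons of
weight. By Lemma~\ref{l:unique}, $\Phi$ is unique, it interchanges $\cL_0$
and $\cL_1$, and $\tau\Phi_\pm\tau=\Phi_\mp$. The operators
$\Phi_\pm(z):=z^D\Phi_\pm z^{-D}$ form an intertwiner $\Phi(z)$ with values
in $V_z$.

\section{Construction of the local kernel}

In this section $p\ge3$ is the norm of a prime in $\cI$, and $q=p^{-1/2}$.
Put
\begin{equation}\label{e:E}
E(X)=\prod_{k\ge1}\frac{1-p^{-2k}X^2}{1-p^{1-2k}X^2}.
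\end{equation}

\begin{proposition}\label{p:local}
There are finite dimensional Hilbert spaces $\cH_j$ for $j\ge0$, with
$\cH_0=\cH_1=\mathbb C$, linear maps $a(i,j):\cH_j\to\cH_i$, and unitary
involutions $\sigma$ of the $\cH_j$, with the following properties.
\begin{enumerate}
\item $a(i,j)^*=a(j,i)$, $a(0,0)=a(1,0)=1$ and $a(1,1)=0$.
\item $\sigma a(i,j)\sigma=(-1)^{ij}a(i,j)$, and $\sigma=1$ on $\cH_0$ and
$\cH_1$.
\item The series $Z_{j'j}(X):=\sum_{i\ge0}a(j',i)a(i,j)X^i$ satisfies
\[
Z_{j'j}(X)=E(X)P_{j'j}(X)\times
\begin{cases}1+X&\text{if $j+j'$ is even},\\ 1-X^2&\text{if $j+j'$ is odd},\end{cases}
\]
where $P_{j'j}$ is an operator valued polynomial with
\[
P_{j'j}(X)=(pX^2)^{\lfloor(j+j')/2\rfloor}P_{j'j}\bigl(1/(pX)\bigr).
\]
\item If $j+j'$ is even, then $P_{j'j}(1/p)=\delta_{j'j}\,\mathrm{id}$.
In particular $P_{00}=1$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.

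\subsection{Self-adjointness}
Put $\Theta_\pm=(-q)^{-D}\Phi_\pm$. The intertwining property of $\Phi$ is
equivalent to $\Theta_\pm k_1=q^{\pm1/2}k_1\Theta_\pm$ and
\begin{equation}\label{e:Theta}
\begin{aligned}
\Theta_+e_1&=-q^{1/2}e_1\Theta_++k_1\Theta_-,&\qquad
\Theta_-e_1&=-q^{3/2}e_1\Theta_-,\\
\Theta_-f_1&=-q^{-1/2}f_1\Theta_-+k_1\Theta_+,&\qquad
\Theta_+f_1&=-q^{-3/2}f_1\Theta_+,
\end{aligned}
\end{equation}
together with the relations obtained by interchanging the indices $0,1$ and
the operators $\Theta_+,\Theta_-$. Taking adjoints interchanges the two rows
of \eqref{e:Theta}, and shows that the pair $(\Theta_-^*,\Theta_+^*)$
satisfies the same relations as $(\Theta_+,\Theta_-)$. The normalizations
agree, so $\Theta_\pm^*=\Theta_\mp$ by Lemma~\ref{l:unique}.

Let $\cH_j$ be the piece of degree $j$ in $\cL_0$. We identify $\cH_0$ and
$\cH_1$ with $\mathbb C$ by the unit vectors $|0\rangle$ and $f_0|0\rangle$.
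Let $a(i,j)$ be the blocks of
\[
a:=\tau(\Theta_++\Theta_-)|_{\cL_0}.
\]
Since $\Theta_++\Theta_-$ is self-adjoint and commutes with $\tau$, we have
$a(i,j)^*=a(j,i)$. Clearly $a(0,0)=1$. The first relation in \eqref{e:Theta}
gives $a(1,0)=\langle1|e_1\Theta_+|0\rangle=1$.

Say that a vector of $\cL_0$ has weight $\ell$ if $k_1$ acts on it by
$q^\ell$. The weights in $\cH_j$ are integers congruent to $j$ modulo $2$,
and $\cH_0,\cH_1$ have weights $0,1$. As $k_0k_1=q^{1/2}$ on $\cL$, the
operator $\tau\Theta_+$ sends weight $\ell$ to weight $1-\ell$, and
$\tau\Theta_-$ sends it to weight $-\ell$. Hence $a(1,1)=0$. Let $\sigma$ act
on weight $\ell$ by $(-1)^{\ell(\ell-1)/2}$. This sign is unchanged under
$\ell\mapsto1-\ell$, and is multiplied by $(-1)^\ell$ under
$\ell\mapsto-\ell$. This proves (1) and (2).

\subsection{The local functional equation}
Put $X=-qz_2/z_1$ and $X'=-qz_1/z_2=1/(pX)$. The composite
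$\Phi(z_1)\Phi(z_2)$ is an intertwiner on $\cL_0$ with values in
$V_{z_1}\otimes V_{z_2}$, whose coefficients are formal series. Its
components are
\begin{equation}\label{e:two}
\Phi_\epsilon(z_1)\Phi_{\epsilon'}(z_2)
=(-qz_1)^D\,\Theta_\epsilon X^D\Theta_{\epsilon'}\,z_2^{-D}.
\end{equation}
Since $e_1|0\rangle=f_1|0\rangle=0$, its vacuum coefficient is fixed by $k_1$
and killed by $e_1$. Therefore
\[
\langle0|\Phi(z_1)\Phi(z_2)|0\rangle=E_0(X)\,(v_{+-}+Xv_{-+}),
\qquad E_0(X):=\langle0|\Theta_-^*X^D\Theta_-|0\rangle .
\]
Here $E_0$ is an even power series with non-negative coefficients and
constant term $1$. We first prove (3) and (4) with $E_0$ in place of $E$.

By Lemma~\ref{l:unique}, all coefficients of
$T(z_1,z_2):=E_0(X)^{-1}\Phi(z_1)\Phi(z_2)$ are Laurent polynomials in
$z_1,z_2$. From \eqref{e:R} we find
\[
\check R(v_{+-}+Xv_{-+})=\lambda\,(v_{+-}+X'v_{-+}),\qquad
\lambda=\frac{z_1(1-X^2)}{z_2(1-X'^2)}.
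\]
Thus $\check R\,T(z_1,z_2)=\lambda\,T(z_2,z_1)$, again by
Lemma~\ref{l:unique}.

Let $t_0$ be the linear form equal to $1$ on $v_{+-},v_{-+}$ and to $0$ on
$v_{++},v_{--}$. Let $t_1$ be the form with these values interchanged. Then
\[
t_0\check R=\lambda\,\frac{1+X'}{1+X}\,t_0,\qquad t_1\check R=t_1 .
\]
It follows that
\[
\frac{t_0T(z_1,z_2)}{1+X}\qquad\text{and}\qquad
\frac{z_2\,t_1T(z_1,z_2)}{1-X^2}
\]
are symmetric in $z_1,z_2$. By weights, $t_0T$ has blocks only for $j+j'$
even, and $t_1T$ only for $j+j'$ odd. By \eqref{e:two}, the block in question
is $(-qz_1)^{j'}z_2^{-j}Z_{j'j}(X)/E_0(X)$. So $Z_{j'j}/E_0$ is a polynomial.
Since $(z_2/z_1)^2=pX^2$, the symmetry is exactly the functional equation of
$P_{j'j}$. That equation also shows that $P_{j'j}$ has no pole at $X=\pm1$.
This proves (3).

At $z_2=-qz_1$, that is at $X=1/p$, the form $t_0$ is a homomorphism from
$V_{z_1}\otimes V_{z_2}$ to the trivial module. Indeed
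$t_0(e_1v_{--})=q^{1/2}z_1+q^{-1/2}z_2=0$, and $f_1,e_0,f_0$ give the same
condition. Hence $t_0T=(1+X)\,\mathrm{id}$ there, by Lemma~\ref{l:unique}.
This proves (4).

\subsection{The scalar factor}
The identity $E_0=E$ is the known formula for the two point function (see
\cite{DJO,JM}). We include a proof in our normalization. Consider
\[
\Gamma(X,Y)=\sum_{i,j}a(0,i)a(i,j)a(j,0)X^iY^j=\sum_jZ_{0j}(X)a(j,0)Y^j,
\]
and write
\[
\frac{\Gamma(X,Y)}{E_0(X)E_0(Y)E_0(p^{1/2}XY)}
=\sum_jN_j(X)Y^j=\sum_{i,j}n_{ij}X^iY^j .
\]
By (1) we have $n_{ij}=\overline{n_{ji}}$. The coefficient of $Y^{2k}$ in
$E_0(Y)^{-1}E_0(p^{1/2}XY)^{-1}$ is a symmetric form of degree $k$ in $1$ and
$pX^2$. So by (3), $N_j$ equals $(1+X)P_j$ for $j$ even and $(1-X^2)P_j$ for
$j$ odd, where $P_j$ is a polynomial with
$P_j(X)=(pX^2)^{\lfloor j/2\rfloor}P_j(1/(pX))$.

In particular $\deg N_j\le j+1$. By symmetry, $P_j$ vanishes to order at
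least $j-1$ at $X=0$, and then the functional equation gives
$\deg P_j\le1$. Hence $N_j=0$ for $j\ge3$, and we find successively
\[
N_0=1+X,\qquad N_1=1-X^2,\qquad N_2=-X(1+X).
\]
Now take the part of $\Gamma(X,Y)/E_0(X)$ which is even in $Y$, and put
$X=1/p$. By (4), the result is $1+1/p$. Therefore
\[
E_0(Y)\,E_0(p^{-1/2}Y)\,(1-p^{-1}Y^2)=1 .
\]
This equation determines $E_0$, and \eqref{e:E} satisfies it. The proof of
Proposition~\ref{p:local} is complete. \qed

\medskip
We note two consequences. Since $Z_{jj}(1/p)=(1+1/p)E(1/p)\,\mathrm{id}$ and
$(1+1/p)E(1/p)\le2$, we have
\begin{equation}\label{e:locbound}
\|a(i,j)\|^2\le2p^{\min(i,j)}.
\end{equation}
From $Z_{00}$ we obtain
\begin{equation}\label{e:loczero}
\sum_{k\ge0}\|a(2k,0)\|^2X^{2k}=\sum_{k\ge0}\|a(2k+1,0)\|^2X^{2k}=E(X).
\end{equation}

\section{The global kernel and its functional equation}

\subsection{Definition of the kernel}
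We attach a subscript $\fp$ to the objects of Proposition~\ref{p:local} for
$p=\Nm\fp$. Put $\tilde a_\fp=a_\fp$ if $B(\fp,\fp)=1$, and
$\tilde a_\fp=\sigma_\fp a_\fp$ if $B(\fp,\fp)=-1$. For $\fm,\fn\in\cI$,
define
\[
\cH_\fn:=\bigotimes_\fp\cH_{\fp,v_\fp(\fn)},\qquad
A(\fm,\fn):=(\fm\,|\,\fn)\bigotimes_\fp
\tilde a_\fp\bigl(v_\fp(\fm),v_\fp(\fn)\bigr):\cH_\fn\to\cH_\fm .
\]
If $\fm$ and $\fn$ are square-free, then $\cH_\fm=\cH_\fn=\mathbb C$ and
\begin{equation}\label{e:sf}
A(\fm,\fn)=\chi_\fn(\fm).
\end{equation}
Proposition~\ref{p:local}\,(1) and (2) give
$\tilde a_\fp(j,i)=B(\fp,\fp)^{ij}\tilde a_\fp(i,j)^*$. Hence by
\eqref{e:rec}, for all $\fm,\fn\in\cI$,
\begin{equation}\label{e:sym}
A(\fn,\fm)=B(\fm,\fn)\,A(\fm,\fn)^* .
\end{equation}

Let $A_{M,N}$ be the block matrix $(A(\fm,\fn))$ with $M\le\Nm\fm<2M$ and
$N\le\Nm\fn<2N$. We shall deduce Theorem~\ref{t:main} from the following
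stronger statement.

\begin{theorem}\label{t:kernel}
For $M,N\ge1$, we have $\|A_{M,N}\|^2\ll M+N$.
\end{theorem}

\subsection{The Dirichlet series}
Fix classes $c,c'\in G$ and a character $\eta$ of $G$. There are only finitely
many such triples, and the objects $\gamma,R,\rho,r$ below depend only on the
triple. For $\cl(\fn)=c$ and $\cl(\fn')=c'$, put
\[
Z(s):=\sum_{\fm\in\cI}\eta(\fm)A(\fn',\fm)A(\fm,\fn)\,\Nm\fm^{-s},
\qquad
\chi:=\eta\,\eta_{c'}\chi_\fn\chi_{\fn'}\in\mathcal X .
\]
The components $\chi_v$ for $v\in S$ depend only on the triple. Let
$\mathfrak f_S$ be the part of the conductor of $\chi$ in $S$, let $d_F$ be
the discriminant of $F$, and let $\zeta^S$ be the Dedekind zeta function
without the Euler factors in $S$. Put
\[
\gamma(s)=(|d_F|\Nm\mathfrak f_S)^{s/2}\prod_{v\in S}L(s,\chi_v),\qquad
\mathcal E(s)=\prod_{\fp\in\cI}E_\fp(\Nm\fp^{-s})
=\prod_{k\ge1}\frac{\zeta^S(2s+2k-1)}{\zeta^S(2s+2k)},
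\]
and
\[
R(s):=(2s-1)\,\zeta^S(2s)\,\gamma(s)/\mathcal E(s).
\]

\begin{proposition}\label{p:FE}
The series $Z(s)$ converges absolutely for $\operatorname{Re}s>1$. The function
\[
\Lambda(s):=\Nm(\fn\fn')^{(s-1)/2}R(s)Z(s)
\]
continues meromorphically to $\mathbb C$, decreases rapidly in vertical
strips, and satisfies
\[
\Lambda(1-s)=-\Lambda(s).
\]
It is holomorphic apart from at most simple poles at $s=0$ and $s=1$. Both
residues equal $r\,\delta_{\fn'\fn}\,\mathrm{id}$, for a constant $r$.
\end{proposition}

\begin{proof}
Write $j=v_\fp(\fn)$ and $j'=v_\fp(\fn')$. By \eqref{e:sym} and
$\sigma_\fp^2=1$, we have
\[
Z(s)=\bigotimes_\fp Z_{\fp,j'j}(\epsilon_\fp\Nm\fp^{-s}),\qquad
\epsilon_\fp=\eta(\fp)\eta_{c'}(\fp)\prod_{\fl\ne\fp}\chi_\fl(\fp)^{v_\fl(\fn\fn')}
=\pm1 .
\]
The convergence follows from Proposition~\ref{p:local}\,(3) and (4). If
$j+j'$ is even, then $\epsilon_\fp=\chi(\fp)$. If $j+j'$ is odd, then $\chi$
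has conductor exponent one at $\fp$. Since $1+X=(1-X^2)/(1-X)$, we obtain
\begin{multline*}
\Lambda(s)=(2s-1)\,\Nm(\fn\fn')^{-1/2}\,\xi(s,\chi)\\
\times\bigotimes_{\fp\mid\fn\fn'}\Nm\fp^{\lfloor(j+j')/2\rfloor s}
P_{\fp,j'j}(\epsilon_\fp\Nm\fp^{-s}),
\end{multline*}
where $\xi(s,\chi)=(|d_F|C(\chi))^{s/2}\prod_vL(s,\chi_v)$. A quadratic Hecke
character has root number one, so $\xi(s,\chi)=\xi(1-s,\chi)$. Each factor of
the tensor product is invariant under $s\mapsto1-s$, by
Proposition~\ref{p:local}\,(3). This gives the functional equation and the
decay.

Poles occur only if $\chi=1$. In that case all $j+j'$ are even and all
$\epsilon_\fp=1$. By Proposition~\ref{p:local}\,(4), the tensor product at
$s=1$ is then $\Nm\fn\,\delta_{\fn'\fn}\,\mathrm{id}$. Thus we may take
$r=\operatorname{Res}_{s=1}\xi(s,1)$ if $c=c'$ and $\eta=\eta_c$, and $r=0$
otherwise.
\end{proof}

\subsection{A summation formula}
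Define a function on $\mathbb R$ by
\[
\rho(h):=\frac1{2\pi i}\int_{(2)}R(s)e^{-(s-1/2)h}\,ds .
\]

\begin{lemma}\label{l:R}
The function $R(s)$ is holomorphic for $\operatorname{Re}s\ge0$, and it is
positive for real $s\ge1/2$. For every $J\ge0$ we have
\[
\rho(h)\ll_Je^{-Jh}\quad(h\ge0),\qquad
\rho(h)\ll_Je^{-|h|/2}(1+|h|)^{-J}\quad(h\le0).
\]
Moreover $\int\rho(h)e^{(s-1/2)h}\,dh=R(s)$ for real $s\ge0$.
\end{lemma}

\begin{proof}
The quotient $\mathcal E(s)/\zeta^S(2s+1)$ and its inverse are holomorphic and
bounded for $\operatorname{Re}s\ge-1/4$. For finite $v\in S$, the function
$(1-\Nm v^{-2s})L(s,\chi_v)$ is entire. Let $n_\infty$ be the number of
archimedean places. At $s=0$ the archimedean factors have a pole of order at
most $n_\infty$, while $\zeta_F(2s)/\zeta^S(2s+1)$ has a zero of order
$n_\infty$. Since $\zeta_F$ has no zero on $\operatorname{Re}s\ge1$, the
holomorphy follows. The positivity is clear, as $(2s-1)\zeta^S(2s)>0$ for
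$s\ge1/2$.

By the classical zero-free region, $1/\zeta^S(2s+1)$ and each of its
derivatives grow at most polynomially for $\operatorname{Re}s\ge0$. So $R$
and its derivatives decrease rapidly in vertical strips there. For $h\ge0$ we
move the contour to the right. For $h\le0$ we move it to
$\operatorname{Re}s=0$ and integrate by parts. The last assertion is Fourier
inversion.
\end{proof}

Put $x_\fn=\log\Nm\fn$ and $\alpha(\fm,\fn)=\Nm(\fm\fn)^{-1/4}A(\fm,\fn)$.

\begin{proposition}\label{p:sum}
For any even $K\in C_c^\infty(\mathbb R)$, we have
\begin{multline*}
\sum_{\fm\in\cI}\eta(\fm)\,\alpha(\fn',\fm)\alpha(\fm,\fn)\,
(\rho*K)\Bigl(x_\fm-\frac{x_\fn+x_{\fn'}}2\Bigr)\\
=r\,\delta_{\fn'\fn}\int K(h)\cosh(h/2)\,dh\cdot\mathrm{id}.
\end{multline*}
\end{proposition}

\begin{proof}
By the definition of $\rho$, the left hand side equals
$\int K(h)\theta(h)\,dh$, where
\[
\theta(h)=\frac1{2\pi i}\int_{(2)}\Lambda(s)e^{(s-1/2)h}\,ds .
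\]
Move the contour to $\operatorname{Re}s=-1$ and apply
Proposition~\ref{p:FE}. This gives
$\theta(h)+\theta(-h)=2r\,\delta_{\fn'\fn}\cosh(h/2)\,\mathrm{id}$, and the
formula follows because $K$ is even.
\end{proof}

\section{A preliminary bound}

Here we extend Theorem~\ref{t:GL} to the kernel $A$.

\begin{proposition}\label{p:prelim}
For $M,N\ge1$, we have
$\|A_{M,N}\|\ll_\varepsilon(MN)^\varepsilon(M+N)^{1/2}$.
\end{proposition}

\begin{proof}
We use twice the following consequence of the Cauchy--Schwarz inequality.
Suppose that $T=\sum_\nu T_\nu$, where the block matrix $T_\nu$ is supported
on a set $I_\nu$ of rows and a set $J_\nu$ of columns. If each row lies in at
most $t$ of the $I_\nu$ and each column in at most $t$ of the $J_\nu$, then
\begin{equation}\label{e:overlap}
\|T\|\le t\max_\nu\|T_\nu\| .
\end{equation}
Below, $\varepsilon$ may change from line to line.

First we treat coprime pairs. Write $\fm=\fm_0\fc^2$ with $\fm_0$
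square-free, and put $y_\fm=\bigotimes_\fp a_\fp(v_\fp(\fm),0)1\in\cH_\fm$.
Since $\sigma a(i,0)=a(i,0)$, for coprime $\fm,\fn$ we have
\begin{equation}\label{e:coprime}
A(\fm,\fn)=\chi_{\fn_0}(\fm_0)\,y_\fm y_\fn^* .
\end{equation}
By \eqref{e:loczero}, for each $\fm_0$,
\[
\sum_{\Nm\fc^2\le M}\|y_{\fm_0\fc^2}\|^2
\le M^\varepsilon\mathcal E(\varepsilon)\ll_\varepsilon M^\varepsilon .
\]
Consider the matrix given by the right hand side of \eqref{e:coprime} for
all $\Nm\fm\le M$ and $\Nm\fn\le N$. It is the matrix of
Theorem~\ref{t:GL}, multiplied on the two sides by matrices of norm
$\ll M^\varepsilon$ and $\ll N^\varepsilon$. We impose the coprimality by the
sum $\sum_{\mathfrak d\mid\fm,\,\mathfrak d\mid\fn}\mu(\mathfrak d)$. Up to
sign, each $\mathfrak d$ contributes a submatrix. By \eqref{e:overlap} and
the divisor bound,
\begin{equation}\label{e:coprimebound}
\Bigl\|\bigl(A(\fm,\fn)\mathbf 1_{(\fm,\fn)=1}\bigr)_{\Nm\fm\le M,\ \Nm\fn\le N}\Bigr\|
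\ll_\varepsilon(MN)^\varepsilon(M+N)^{1/2}.
\end{equation}

In general, write $\fm=\fa\fm'$ and $\fn=\fb\fn'$, where $\fa$ and $\fb$ are
the parts of $\fm$ and $\fn$ supported on their common primes. We decompose
$A_{M,N}$ according to $(\fa,\fb)$. As $\fa$ and $\fb$ have the same prime
divisors, a given row or column occurs for $O_\varepsilon((MN)^\varepsilon)$
pairs $(\fa,\fb)$, by the divisor bound and Rankin's trick.

For fixed $(\fa,\fb)$, the entry is
$A(\fa,\fb)\otimes A(\fm',\fn')\mathbf 1_{(\fm',\fn')=1}$, multiplied by the
signs $(\fm'\,|\,\fb)$ and $(\fa\,|\,\fn')$. These signs do not affect the
norm. By \eqref{e:locbound},
$\|A(\fa,\fb)\|^2\ll(MN)^\varepsilon\min(\Nm\fa,\Nm\fb)$. Hence by
\eqref{e:coprimebound}, the square of the norm of this piece is
\[
\ll_\varepsilon(MN)^\varepsilon\min(\Nm\fa,\Nm\fb)
\Bigl(\frac M{\Nm\fa}+\frac N{\Nm\fb}\Bigr)\le(MN)^\varepsilon(M+N).
\]
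We conclude by \eqref{e:overlap}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

\subsection{Reduction to an operator inequality}
Let $H\ge2$ and $0<\delta\le H^{-2}$. Eventually $H$ will be a large constant,
and $\delta$ will tend to zero. In this section, implied constants do not
depend on $H$ or $\delta$ unless this is indicated.

Put $\cH=\bigoplus_{\fn\in\cI}\cH_\fn$. Let $\Pi_c$ be the orthogonal
projection onto the summands with $\cl(\fn)=c$. We let a character $\eta$ of
$G$ act on $\cH$ as $\sum_c\eta(c)\Pi_c$. Put
\[
\alpha_\delta(\fm,\fn)=\Nm(\fm\fn)^{-\delta}\alpha(\fm,\fn).
\]
For $g\in C_c^\infty(\mathbb R)$, let $\psi(g)$ be the matrix with entries
$g(x_\fm-x_\fn)\,\alpha_\delta(\fm,\fn)$.

Multiplying $g(u)$ by $e^{itu}$ conjugates $\psi(g)$ by the unitary diagonal
operator $\Nm\fn^{it}$. Hence by Fourier inversion,
\begin{equation}\label{e:mult}
\|\psi(g'g)\|\ll\|\widehat{g'}\|_{L^1}\|\psi(g)\|
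\qquad\text{for }g,g'\in C_c^\infty(\mathbb R).
\end{equation}

We use the weight
\[
\omega(u):=\bigl(2\cosh(u/H^2)\bigr)^{-H^2/4},\qquad
\nu(u):=-\frac{\omega'(u)}{\omega(u)}=\frac14\tanh(u/H^2).
\]
It satisfies $e^{-|u|/4}\ll_H\omega(u)\le e^{-|u|/4}$. Fix an even function
$\varphi\in C_c^\infty(-1,1)$ with $\varphi\ge0$ and
$\sum_{k\in\mathbb Z}\varphi(u-k)=1$. Put
\[
g_k(u):=\omega(u)\varphi(u/H-k),\qquad
\kappa:=\sup_{k\in\mathbb Z}\|\psi(g_k)\| .
\]

\begin{lemma}\label{l:finite}
We have $\kappa<\infty$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:prelim}, the block of $\alpha_\delta$ with
$2^i\le\Nm\fm<2^{i+1}$ and $2^j\le\Nm\fn<2^{j+1}$ has norm
$\ll_\delta2^{|i-j|/4}$. The corresponding block of $\psi(g_k)$ vanishes
unless $|(i-j)\log2-Hk|\le H+1$. Since
$\|\widehat{g_k}\|_{L^1}\ll_He^{-H|k|/4}$, Fourier inversion shows that this
block has norm $O_{H,\delta}(1)$. The non-zero blocks lie on $O(H)$
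diagonals.
\end{proof}

The following inequality is the core of the proof.

\begin{proposition}\label{p:key}
We have $\kappa^3\ll H\kappa+H^{-1}\kappa^3$.
\end{proposition}

We first show that it implies our main results.

\begin{proof}[Proof of Theorem~\ref{t:kernel}]
Fix $H$ large enough in terms of $F$. By Lemma~\ref{l:finite} and
Proposition~\ref{p:key}, we have $\kappa\ll1$ uniformly in $\delta$. Let
$u_0=\log(M/N)$. Let $g$ be the translate by $u_0$ of a fixed function in
$C_c^\infty(-2,2)$ which equals $1$ on $[-1,1]$. The sum
$g=\sum_k(g/\omega)g_k$ has $O(1)$ non-zero terms, and the Fourier transform
of $g/\omega$ has $L^1$-norm $\ll e^{|u_0|/4}$. So
$\|\psi(g)\|\ll e^{|u_0|/4}$ by \eqref{e:mult}. Restrict $\psi(g)$ to
$M\le\Nm\fm<2M$ and $N\le\Nm\fn<2N$, and let $\delta\to0$. We obtain
\[
\|A_{M,N}\|\ll(MN)^{1/4}e^{|u_0|/4}=\max(M,N)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
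Let $\chi\in\mathcal X$, and let $\fn$ be the part of its conductor prime to
$S$. Then $\fn$ is square-free and $\Nm\fn\asymp C(\chi)$. Moreover
$\chi=\chi'\chi_\fn$, where $\chi'$ lies in the finite set of elements of
$\mathcal X$ which are unramified outside $S$. A square-free ideal is of the
form $\fm_S\fm$, where $\fm\in\cI$ and $\fm_S$ lies in a finite set. We fix
$\chi'$ and $\fm_S$. By \eqref{e:sf},
\[
\chi(\fm_S\fm)=\chi(\fm_S)\,\chi'(\fm)\,A(\fm,\fn).
\]
The first factor is bounded and depends only on $\chi$, and the second is
absorbed into the coefficients. The ideals $\fm$ and $\fn$ lie in $O(1)$
dyadic ranges, so Theorem~\ref{t:kernel} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
By Theorem~\ref{t:main}, the dyadic block of $(\chi(\fm))$ with indices
$(i,j)$ has norm $\ll(2^i+2^j)^{1/2}$. Suppose that $Q\ge M$; the other case
is symmetric. The square of the norm of the whole matrix is
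\[
\ll\sum_{2^j\le M}\ \sum_{2^i\le Q}(2^i+2^j)
\ll\sum_{2^j\le M}\bigl(Q+(j+1)2^j\bigr)\ll Q\log2M .
\]
This proves (1). The block $(i,j)$ has $O(2^i)$ rows and $O(2^j)$ columns, so
it contributes $\ll(2^i+2^j)^{1/2}2^{(i+j)/2}$ to the sum in (2). Summing
the geometric series proves (2).
\end{proof}

\subsection{Approximate anticommutation relations}
Fix a triple $(c,c',\eta)$ as in Section~4. For a function $W$ on
$\mathbb R^2$, let $\Psi(W)$ be the matrix, indexed by $\cl(\fn')=c'$ and
$\cl(\fn)=c$, with entries
\[
\sum_{\fm\in\cI}\eta(\fm)\,\alpha_\delta(\fn',\fm)\alpha_\delta(\fm,\fn)\,
W(x_{\fn'}-x_\fm,\ x_\fm-x_\fn).
\]
Thus $\Psi(g\otimes g')=\Pi_{c'}\,\psi(g)\,\eta\,\psi(g')\,\Pi_c$. For
$b\in C_c^\infty(\mathbb R^2)$, put
\[
W_b(u,v):=\omega(u)\,\omega(v)\,b(u/H,v/H).
\]

\begin{lemma}\label{l:box}
If $b$ is supported in a square of side $4$, then
$\|\Psi(W_b)\|\ll\kappa^2\|b\|_{C^4}$.
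\end{lemma}

\begin{proof}
We have $W_b(u,v)=\sum_{k,l}g_k(u)g_l(v)b(u/H,v/H)$, with $O(1)$ non-zero
terms. Write $b$ as a Fourier integral and argue as for \eqref{e:mult}, using
$\|\widehat b\|_{L^1}\ll\|b\|_{C^4}$.
\end{proof}

For $W\in C_c^\infty(\mathbb R^2)$, define
\[
\mathcal TW(u,v):=\int\rho(h)e^{2\delta h}\,W(u+h,v-h)\,dh,\qquad
W^\dagger(u,v):=e^{2\delta(v-u)}W(v,u).
\]
The sum and the integral in each entry of $\Psi(\mathcal TW)$ converge
absolutely, by Proposition~\ref{p:FE} and the decay of $\rho(h)$ as
$h\to+\infty$.

\begin{lemma}\label{l:exact}
We have
\[
\bigl\|\Psi(\mathcal TW)+\Psi(\mathcal TW^\dagger)\bigr\|
\ll\int e^{-2\delta w}\,|W(-w,w)|\cosh(w/2)\,dw .
\]
\end{lemma}

\begin{proof}
Fix $\fn,\fn'$. Put $t=x_{\fn'}-x_\fn$ and $w=x_\fm-(x_\fn+x_{\fn'})/2$, so
that
\[
(x_{\fn'}-x_\fm,\ x_\fm-x_\fn)=(t/2-w,\ t/2+w).
\]
The function
\[
K(w):=e^{-2\delta w}W(t/2-w,t/2+w)+e^{2\delta w}W(t/2+w,t/2-w)
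\]
is even, and
\[
\mathcal T(W+W^\dagger)(t/2-w,t/2+w)=e^{2\delta w}(\rho*K)(w).
\]
We also have
\[
e^{2\delta w}\alpha_\delta(\fn',\fm)\alpha_\delta(\fm,\fn)
=\Nm(\fn\fn')^{-2\delta}\alpha(\fn',\fm)\alpha(\fm,\fn).
\]
By Proposition~\ref{p:sum}, the matrix in question is therefore diagonal, with
the scalar entries
$2r\,\Nm\fn^{-4\delta}\int e^{-2\delta w}W(-w,w)\cosh(w/2)\,dw$.
\end{proof}

Next we show that $\mathcal T$ acts on each $W_b$ nearly as a scalar.

\begin{lemma}\label{l:eigen}
Let $b$ be supported in $[k-1,k+1]\times[l-1,l+1]$, and put
$\mu=\nu(Hl)-\nu(Hk)$, so that $|\mu|<1/2$. Then
\[
\bigl\|\Psi(\mathcal TW_b)-R(\tfrac12+\mu+2\delta)\,\Psi(W_b)\bigr\|
\ll H^{-1}\kappa^2\|b\|_{C^5}.
\]
\end{lemma}

\begin{proof}
We have $W_b(u+h,v-h)=W_{b_h}(u,v)$, where
\begin{align*}
b_h(s,t)&=m_h(s,t)\,b(s+h/H,\ t-h/H),\\
m_h(s,t)&=\exp\int_0^h\bigl(\nu(Ht-y)-\nu(Hs+y)\bigr)\,dy .
\end{align*}
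Since $|\nu|<1/4$, both $m_h$ and $e^{\mu h}$ are at most $e^{|h|/2}$. Since
$\nu^{(j)}\ll_jH^{-2j}$, the partial derivatives of $\log m_h$ of orders $1$
to $4$ are $O(|h|/H)$.

Suppose that $|h|\le H$. Then $b_h-e^{\mu h}b$ is supported in
$[k-2,k+2]\times[l-2,l+2]$, and on this square
$\log m_h=\mu h+O(|h|/H)$. Hence
\[
\|b_h-e^{\mu h}b\|_{C^4}\ll e^{|h|/2}(|h|/H)\|b\|_{C^5}.
\]
Suppose that $|h|>H$. Then each of $b_h$ and $e^{\mu h}b$ is supported in a
square of side $2$, and has $C^4$-norm
$\ll e^{|h|/2}(|h|/H)^4\|b\|_{C^4}$. In both cases Lemma~\ref{l:box} gives
\[
\bigl\|\Psi(W_{b_h})-e^{\mu h}\Psi(W_b)\bigr\|
\ll H^{-1}\kappa^2e^{|h|/2}(1+|h|)^4\|b\|_{C^5}.
\]
By Lemma~\ref{l:R}, we have
$\rho(h)e^{2\delta h}\ll e^{-|h|/2}(1+|h|)^{-6}$ and
$\int\rho(h)e^{(\mu+2\delta)h}\,dh=R(\frac12+\mu+2\delta)$. Integration over
$h$ completes the proof.
\end{proof}

From now on, $O(\cdot)$ refers to the operator norm.

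\begin{proposition}\label{p:anti}
Let $l\ge0$ and $k=\pm l$. There is a real number $\beta\ll1$, with $\beta=1$
if $k=l$, such that
\[
\Psi(g_k\otimes g_l)+\beta\,\Psi(g_l\otimes g_k)=O(H+H^{-1}\kappa^2).
\]
\end{proposition}

\begin{proof}
Take $W=g_k\otimes g_l$. The function $W(-w,w)$ is supported in an interval
of length $2H$, on which $w\ge-H$ and hence $e^{-2\delta w}\ll1$. Also
$\omega(w)^2\cosh(w/2)\le1$. So by Lemma~\ref{l:exact},
\[
\Psi(\mathcal TW)+\Psi(\mathcal TW^\dagger)=O(H).
\]
We have $W^\dagger=e^{-2\delta H(l-k)}W_{b'}$, where
\[
b'(s,t)=\varphi(s-l)\varphi(t-k)\,e^{2\delta H((t-k)-(s-l))}.
\]
Since $\delta H\le H^{-1}$, the function $b'$ differs from
$\varphi(s-l)\varphi(t-k)$ by $O(H^{-1})$ in the $C^5$-norm. Note that
$e^{-2\delta H(l-k)}\le1$. Put $\mu=\nu(Hl)-\nu(Hk)\in[0,1/2)$. Then
Lemmas~\ref{l:box} and~\ref{l:eigen} give
\begin{multline*}
R(\tfrac12+\mu+2\delta)\,\Psi(g_k\otimes g_l)
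+e^{-2\delta H(l-k)}R(\tfrac12-\mu+2\delta)\,\Psi(g_l\otimes g_k)\\
=O(H+H^{-1}\kappa^2).
\end{multline*}
By Lemma~\ref{l:R}, the function $R$ is bounded on $[0,2]$, and it is bounded
below by a positive constant on $[1/2,2]$. We divide by the first
coefficient. If $k=l$, then $\mu=0$ and the two coefficients are equal.
\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}
Fix $l\ge0$ and $c\in G$, and put
\[
X=\psi(g_l),\qquad Y=\psi(g_{-l}),\qquad \mathcal R=H+H^{-1}\kappa^2 .
\]

Apply Proposition~\ref{p:anti} with $k=l$, and sum over the two outer classes.
This gives $X\eta X=O(\mathcal R)$ for every character $\eta$ of $G$. Since
$\Pi_c=|G|^{-1}\sum_\eta\eta(c)\,\eta$, we obtain
\begin{equation}\label{e:square}
X\Pi_cX=O(\mathcal R).
\end{equation}

Since $g_{-l}(u)=g_l(-u)$, the reciprocity law \eqref{e:sym} gives
\begin{equation}\label{e:adjoint}
\Pi_cY\eta_c=\Pi_cX^* .
\end{equation}
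Apply Proposition~\ref{p:anti} with $k=-l$ to the triple $(c,c,\eta_c)$. By
\eqref{e:adjoint}, it reads
\begin{equation}\label{e:CAR}
\Pi_cX^*X\Pi_c+\beta\,\Pi_cX\eta_cY\Pi_c=O(\mathcal R).
\end{equation}
The relations \eqref{e:square} and \eqref{e:CAR} are our substitutes for
\eqref{e:model}.

Multiply \eqref{e:CAR} by $X$ on the left. The second term becomes
$\beta(X\Pi_cX)\eta_cY\Pi_c$, which is $O(\kappa\mathcal R)$ by
\eqref{e:square}. The first term becomes $TT^*T$ with $T=X\Pi_c$, and
$\|TT^*T\|=\|T\|^3$. Hence
\[
\|X\Pi_c\|^3\ll\kappa\mathcal R .
\]
By \eqref{e:adjoint}, we have $\|\Pi_cY\|=\|X\Pi_c\|$. Summing over $c$, we
conclude that $\|\psi(g_{\pm l})\|^3\ll\kappa\mathcal R$, uniformly in
$l\ge0$. Taking the supremum over $l$ gives
$\kappa^3\ll H\kappa+H^{-1}\kappa^3$. This proves Proposition~\ref{p:key},
and with it Theorems~\ref{t:kernel} and~\ref{t:main}. \qed

\begin{thebibliography}{99}

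\bibitem{Ar}
J. V. Armitage,
\emph{Zeta functions with a zero at $s=\frac12$.}
Invent. Math. \textbf{15} (1972), 199--205.

\bibitem{BBB}
B. Brubaker, V. Buciumas and D. Bump,
\emph{A Yang--Baxter equation for metaplectic ice.}
Commun. Number Theory Phys. \textbf{13} (2019), 101--148.

\bibitem{BBBG}
B. Brubaker, V. Buciumas, D. Bump and H. P. A. Gustafsson,
\emph{Vertex operators, solvable lattice models and metaplectic Whittaker functions.}
Comm. Math. Phys. \textbf{380} (2020), 535--579.

\bibitem{CG}
G. Chinta and P. E. Gunnells,
\emph{Weyl group multiple Dirichlet series constructed from quadratic characters.}
Invent. Math. \textbf{167} (2007), 327--353.

\bibitem{DJO}
E. Date, M. Jimbo and M. Okado,
\emph{Crystal base and $q$-vertex operators.}
Comm. Math. Phys. \textbf{155} (1993), 47--69.

\bibitem{FF}
B. Fisher and S. Friedberg,
\emph{Double Dirichlet series over function fields.}
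Compos. Math. \textbf{140} (2004), 613--630.

\bibitem{FR}
I. B. Frenkel and N. Yu. Reshetikhin,
\emph{Quantum affine algebras and holonomic difference equations.}
Comm. Math. Phys. \textbf{146} (1992), 1--60.

\bibitem{GL}
L. Goldmakher and B. Louvel,
\emph{A quadratic large sieve inequality over number fields.}
Math. Proc. Cambridge Philos. Soc. \textbf{154} (2013), 193--212.

\bibitem{Ha}
T. Hayashi,
\emph{$q$-analogues of Clifford and Weyl algebras: spinor and oscillator
representations of quantum enveloping algebras.}
Comm. Math. Phys. \textbf{127} (1990), 129--144.

\bibitem{HB}
D. R. Heath-Brown,
\emph{A mean value estimate for real character sums.}
Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{JM}
M. Jimbo and T. Miwa,
\emph{Algebraic analysis of solvable lattice models.}
CBMS Regional Conference Series in Mathematics \textbf{85},
Amer. Math. Soc., Providence, RI, 1995.

\bibitem{Li}
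X. Li,
\emph{Moments of quadratic twists of modular $L$-functions.}
Invent. Math. \textbf{237} (2024), 697--733.

\bibitem{Liu}
Z. Liu,
\emph{Explicit quadratic large sieve inequality.}
Preprint, arXiv:2505.09637.

\bibitem{MM}
K. C. Misra and T. Miwa,
\emph{Crystal base for the basic representation of $U_q(\widehat{\mathfrak{sl}}(n))$.}
Comm. Math. Phys. \textbf{134} (1990), 79--88.

\bibitem{On}
K. Onodera,
\emph{Bound for the sum involving the Jacobi symbol in $\mathbb Z[i]$.}
Funct. Approx. Comment. Math. \textbf{41} (2009), 71--103.

\bibitem{Dy}
\emph{The quadratic large sieve on dyadic intervals.}
Preprint, arXiv:2612.48721.

\end{thebibliography}
\end{document}
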